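\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[On Busemann's problem on the minimality of flat discs]
      {On Busemann's problem on the minimality of flat discs in normed spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2010]{52A21 (primary), and 52A38, 49Q20 (secondary)}

\keywords{Intersection body, Busemann's convexity theorem, Hausdorff measure,
projections, spherical harmonics}

\begin{abstract}
Busemann's theorem on the convexity of intersection bodies implies that a disc
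in a hyperplane of a normed space has the least Hausdorff measure among surfaces
with the same boundary. Busemann asked whether this holds for discs of every
dimension $k$; Burago and Ivanov settled the case $k=2$. We give an affirmative
answer for all $k$, in all codimensions, when the two-dimensional central
sections of the unit ball are close to ellipses. The required closeness depends
only on $k$, and no smoothness is assumed. For arbitrary norms we prove
minimality up to a factor of $(C\log k)^k$.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be an origin-symmetric convex body in $\R^n$, and let
$$\|x\|=\min\{a\ge 0: x\in aK\}$$
be the corresponding norm. The {\it intersection body} of $K$ is the star body
whose radius in each direction $\xi$ is $\vol_{n-1}(K\cap\xi^\perp)$. Two basic
theorems about it are due to Busemann. The first says that, for a given volume
of $K$, its volume is largest when $K$ is an ellipsoid. The second \cite{Bu2}
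says that it is convex.

Each theorem raises a question about sections of lower dimension. For the first,
the question was posed by Koldobsky, Paouris, and Zymonopoulou \cite{KPZ}.
Yaskin \cite{Y} answered it for bodies near the Euclidean ball and gave an
estimate for all bodies. Here we study the question that comes from the second.

Denote by $\kappa_k$ the volume of the Euclidean unit ball in $\R^k$. The
{\it Busemann--Hausdorff density} is defined on simple $k$-vectors by
$$\mathcal A(v_1\wedge\dots\wedge v_k)
=\frac{\kappa_k}{\vol_k\{t\in\R^k: t_1v_1+\dots+t_kv_k\in K\}}.$$
If $\Sigma$ is a compact smooth $k$-manifold and $f:\Sigma\to\R^n$ is Lipschitz,
then $\Area(f)$ is the integral of
$\mathcal A(\partial_1f\wedge\dots\wedge\partial_kf)$ over $\Sigma$. For an
embedded surface this is its $k$-dimensional Hausdorff measure in the metric
given by the norm \cite{Bu1}. A {\it flat disc} is a $k$-dimensional convex body
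$D$ in a $k$-dimensional subspace $E$. We say that $f$ {\it spans} $D$ if it maps
$\partial\Sigma$ homeomorphically onto $\partial D$. The manifold $\Sigma$ need
not be orientable.

\begin{question}\label{Q}
Is it true that $\Area(D)\le\Area(f)$ whenever $f$ spans a flat disc $D$?
\end{question}

The algebraic form of the question asks whether $\mathcal A$ extends to a convex
function on $\Lambda^k\R^n$. The problem goes back to Busemann; see
\cite{BP}, \cite[p.~37]{BS}, and \cite[Problem 7.7.1]{T}. For $k=1$ it is the
triangle inequality, and for $k=n-1$ it is solved by the convexity of the
intersection body. Burago and Ivanov \cite{BI} proved both forms for $k=2$.
Vasilyev \cite{V} treated codimension two in complex normed spaces.

For general $k$, the best estimate we know of comes from comparison with other
notions of area; see \cite{I} and \cite{Be}. Ivanov's area, which is normalized
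by the John ellipsoid, is minimized by flat discs. Together with Ball's volume
ratio bound \cite{Ba}, this gives
\begin{equation}\label{old}
\Area(D)\le \frac{2^k}{\kappa_k}\,\Area(f).
\end{equation}
The $k$-th root of this constant is of order $\sqrt k$.

Our main result, Theorem \ref{main}, is that Question \ref{Q} and its algebraic
form have affirmative answers if every two-dimensional central section of $K$ is
within Banach--Mazur distance $1+\eta_k$ of a disc. The number $\eta_k>0$ does
not depend on $n$. The result covers all bodies sufficiently close to the
Euclidean ball, including polytopes. It also covers bodies arbitrarily far from
the ball, such as the unit balls of $\ell_p^n$ with $p$ in a neighborhood of $2$
that depends only on $k$. We do not settle Question \ref{Q} for arbitrary $K$,
but in Theorem \ref{general} we replace the order $\sqrt k$ in \eqref{old} by
$\log k$.

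As in \cite{Y} and \cite{ANRY}, the local result uses spherical harmonics. The
difficulty is that Banach--Mazur closeness gives no control of the second
derivatives of the norm. In fact, for norms arbitrarily close to the Euclidean
one, every linear projection onto $E$ may increase some area; see the final
remark. We construct a random projection that does not increase area on average.

\section{Preliminaries}\label{Prelim}

Throughout, $2\le k\le n$, and $E$, $F$ are $k$-dimensional subspaces of $\R^n$.
The letters $c$ and $C$ denote positive constants that depend only on $k$.

Averaging over linear maps is the method of \cite{BI}. It was formalized by
De Pauw and Vasilyev \cite{DV} under the name of density contractors. We use it
in the following form.

\begin{lemma}\label{proj}
Let $P$ be a random linear projection of $\R^n$ onto $E$ such that
\begin{equation}\label{contract}
\E\vol_k\big(P(K\cap F)\big)\le R\,\vol_k(K\cap E)\quad\text{for every }F.
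\end{equation}
Then $\Area(D)\le R\Area(f)$ whenever $f$ spans a flat disc $D\subset E$. If
every $E$ admits such a projection with $R=1$, then $\mathcal A$ extends to a
convex function on $\Lambda^k\R^n$.
\end{lemma}

\begin{proof}
If $\xi$ is a simple $k$-vector spanning $F$, then
$$\frac{\mathcal A(P\xi)}{\mathcal A(\xi)}
=\frac{\vol_k(P(K\cap F))}{\vol_k(K\cap E)}.$$
Hence $\E\Area(P\circ f)\le R\Area(f)$. The map $P\circ f$ has degree one modulo
$2$ over the interior of $D$, so it covers $D$, and
$\Area(P\circ f)\ge\Area(D)$.

For the second statement, note that $\xi\mapsto\E\mathcal A(P\xi)$ is a seminorm
on $\Lambda^k\R^n$. On simple vectors it is at most $\mathcal A$, with equality
on $\Lambda^kE$. The supremum of these seminorms over $E$ is the required
extension.
\end{proof}

Let $|\cdot|$ be the Euclidean norm of $\R^k$ and $S$ its unit sphere. From now
on, integrals without a specified domain are taken over $S$ with respect to the
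rotation invariant probability measure. We write $\|\cdot\|_2$ and
$(\cdot,\cdot)$ for the norm and inner product of $L^2(S)$, for both scalar and
vector functions.

The theorem of Figiel, Tomczak-Jaegermann \cite{FT}, and Pisier, combined with
Urysohn's inequality, says that every origin-symmetric convex body in $\R^k$ has
an invertible linear image $L$ such that
\begin{equation}\label{MM}
\left(\frac{\vol_k(L)}{\kappa_k}\right)^{1/k}\int\|x\|_L\le C_0\log k,
\end{equation}
where $C_0$ is an absolute constant; see \cite[Chapters 1--3]{P}.

We denote the spherical gradient by $\nabla$ and the gradient in $\R^k$ by
$\bar\nabla$. If $w$ is a norm on $\R^k$ with $|w-1|\le\delta\le1$ on $S$, then
every subgradient $v$ of $w$ at $x\in S$ satisfies $|v|\le1+\delta$ and
$\langle v,x\rangle\ge1-\delta$. Therefore
\begin{equation}\label{subgr}
|v-x|\le\sqrt{5\delta}.
\end{equation}
A {\it field} is a map $V:S\to\R^k$. We put
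$\Div V=\sum_i\langle\partial_{e_i}V,e_i\rangle$, where $(e_i)$ is an orthonormal
basis of $x^\perp$. Then
\begin{equation}\label{parts}
\int\varphi\Div V=\int\langle V,(k-1)\varphi x-\nabla\varphi\rangle.
\end{equation}

Let $\varphi=\sum\varphi_\ell$ be the spherical harmonic expansion of an odd
function, and let $\lambda_\ell=\ell(\ell+k-2)$. Define
$$G\varphi=\sum\lambda_\ell^{-1}\varphi_\ell,\qquad
\Gamma\varphi=\sum\gamma_\ell\varphi_\ell,\qquad
\gamma_\ell=\min\Big\{1,\frac{9(k+1)}{\lambda_\ell}\Big\},$$
and $\|\varphi\|_{-1}=\|\nabla G\varphi\|_2$. Thus $\|\varphi\|_{-1}$ is the
supremum of $(\varphi,\psi)$ over odd $\psi$ with $\|\nabla\psi\|_2\le1$. These
definitions are applied to odd fields coordinate by coordinate. In particular,
$V_1$ is the linear part of $V$. The operator $G$ inverts the spherical Laplacian
up to sign, and $\Gamma-9(k+1)G$ involves only finitely many harmonics. By the
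$W^{2,q}$ estimates for the Laplacian and the Sobolev embedding,
\begin{equation}\label{ell}
\|G\varphi\|_{C^1}+\|\Gamma\varphi\|_{C^1}\le C\|\varphi\|_\infty.
\end{equation}

We also need the operator
$$(NV)_i=\sum_{j=1}^k(x_i\partial_j-x_j\partial_i)V_j,$$
where in this formula the subscripts denote coordinates. The operators
$x_i\partial_j-x_j\partial_i$ generate rotations, so $N$ is symmetric and
commutes with $G$. If $V=d\,x+W$, with $d$ scalar and $W$ tangent to $S$, then
\begin{equation}\label{N}
NV=\big((k-1)d+\Div W\big)x+W-\nabla d,
\end{equation}
and consequently
\begin{equation}\label{NVV}
(V,NV)=\|W-\nabla d\|_2^2-\|\nabla d\|_2^2+(k-1)\|d\|_2^2.
\end{equation}
Finally, $B(U,V)=(U,NGV)$ is a symmetric bilinear form on odd square-integrable
fields, and
\begin{equation}\label{Bbound}
|B(U,V)|\le C\|U\|_2\|V\|_{-1}.
\end{equation}

\section{Main Results}\label{MainRes}

We begin with the estimate for arbitrary bodies. Its proof is an application of
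trace duality, as developed by Lewis and by Figiel and Tomczak-Jaegermann; see
\cite{FT} and \cite[Chapter 3]{P}.

\begin{theorem}\label{general}
For every origin-symmetric convex body $K$ and every $E$, there is a linear
projection $P$ onto $E$ such that
$$\vol_k\big(P(K\cap F)\big)\le(C_0\log k)^k\vol_k(K\cap E)
\quad\text{for every }F.$$
Hence $\Area(D)\le(C_0\log k)^k\Area(f)$ whenever $f$ spans a flat disc $D$.
\end{theorem}

\begin{proof}
For a linear map $T:\R^k\to\R^n$ put $m(T)=\int\|Tx\|$. This is a norm. Among the
maps $\R^k\to E$ with $m(T)\le1$ choose one with the largest $|\det T|$, and use
it to identify $E$ with $\R^k$. Then $m(I)=1$, and by Jensen's inequality
$$\vol_k(K\cap E)=\kappa_k\int\|x\|^{-k}\ge\kappa_k.$$
For $T:\R^k\to E$ and $t>0$, maximality gives
$\det(I+tT)\le(1+t\,m(T))^k$. Thus $\tr T\le k\,m(T)$.

By the Hahn--Banach theorem, the trace extends with the same bound to all maps
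$\R^k\to\R^n$. The extension has the form $T\mapsto\tr(PT)$, where $P$ is a
projection onto $E$. Since $m(TO)=m(T)$ for orthogonal $O$, the sum of the
singular values of $PT$ is at most $k\,m(T)$. Therefore $|\det PT|\le m(T)^k$.

Given $F$, choose an isomorphism $T:\R^k\to F$ such that $L=T^{-1}(K\cap F)$
satisfies \eqref{MM}. Then
$$\vol_k(P(K\cap F))=|\det PT|\vol_k(L)\le\kappa_k(C_0\log k)^k.$$
The last statement follows from Lemma \ref{proj}.
\end{proof}

To obtain the constant $1$ we need three lemmas. The first translates the
assumption on two-dimensional sections. A {\it norming functional} of $x$ is a
linear functional $g$ on $\R^n$ with $|g|\le\|\cdot\|$ and $g(x)=\|x\|$.

\begin{lemma}\label{almost}
For every $\eps>0$ there is $\eta=\eta(k,\eps)>0$ with the following property.
Suppose that all two-dimensional central sections of $K$ are within
Banach--Mazur distance $1+\eta$ of a disc. Then each $E$ can be identified with
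$\R^k$ so that:
\begin{enumerate}
\item[(a)] $1\le\|x\|\le1+\eps$ for $x\in S$;
\item[(b)] for every $z\in\R^n$ there is $y\in E$ such that
$|g(z)-\langle x,y\rangle|\le\eps\|z\|$ for all $x\in S$ and all norming
functionals $g$ of $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
A normed space whose two-dimensional subspaces are Euclidean satisfies the
parallelogram law, and so is Euclidean. Fix a small $t>0$. By compactness of the
Banach--Mazur compacta, if $\eta$ is small in terms of $k$ and $t$, then every
subspace $Z$ of dimension at most $k+1$ has a Euclidean norm with
$|\cdot|_Z\le\|\cdot\|\le(1+t)|\cdot|_Z$. Taking $Z=E$ gives (a).

Now take $Z=E+\R z$. For $x\in S$ we have $|x|_Z=1+O(t)$. Applying \eqref{subgr}
in $Z$, we get $|g(z)-\langle x,z\rangle_Z|\le C\sqrt t\,\|z\|$. The function
$x\mapsto\langle x,z\rangle_Z$ is linear on $E$, which gives (b).
\end{proof}

The next lemma is our substitute for a bound on the second derivatives of a
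norm. For a field $X$ we put $\|X\|_{1,2}^2=\|X\|_2^2+\|\nabla X\|_2^2$.

\begin{lemma}\label{taylor}
Let $w$ be a norm on $\R^k$ with $|w-1|\le\delta$ on $S$, and let $X$ be a tangent
field with $\|X\|_{C^1}\le\delta$. If $\delta\le c$, then
$$\int\big(w(x+X)-w(x)-\langle\nabla w,X\rangle\big)
\le\frac12\|X\|_2^2+C\sqrt\delta\,\|X\|_{1,2}^2.$$
\end{lemma}

\begin{proof}
Since $\int\langle\nabla w,X\rangle=-\int w\Div X$, we may assume by uniform
approximation that $w$ is smooth away from the origin. Fix $t\in[0,1]$ and put
$$\nu(x)=\bar\nabla w(x+tX),\qquad A(x)=\bar\nabla^2w(x+tX).$$
By \eqref{subgr}, $|\nu-x|\le C\sqrt\delta$. The matrix $A$ is positive
semidefinite and annihilates $x+tX$, so
$\langle Ax,x\rangle=t^2\langle AX,X\rangle\le\delta^2\tr A$. For a tangent vector
$e$ we have $\partial_e\nu=A(e+t\partial_eX)$. It follows that
$\Div\nu\ge(1-C\delta)\tr A\ge\frac12\tr A$, and that
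\begin{align*}
\langle AX,X\rangle&\le\langle\partial_X\nu,X\rangle+C\delta|X|^2\tr A\\
&\le|X|^2+\langle\partial_X(\nu-x),X\rangle+C\delta|X|^2\Div\nu.
\end{align*}
Integrate the last two terms by parts, moving the derivatives off $\nu-x$ and
$\nu$. This gives
$$\int\langle AX,X\rangle\le\|X\|_2^2+C\sqrt\delta\,\|X\|_{1,2}^2.$$
The left-hand side is the second derivative of $t\mapsto\int w(x+tX)$, and
Taylor's formula finishes the proof.
\end{proof}

The third lemma is an inequality between quadratic forms.

\begin{lemma}\label{quad}
Let $V=d\,x+\nabla d+H$, where $d$ is an even Lipschitz function on $S$ and $H$ is
an odd square-integrable tangent field. Put
$\|V\|_*^2=\|d\|_2^2+(H,\Gamma H)$. Then $\|V\|_{-1}\le C\|V\|_*$, and
\begin{equation}\label{quadineq}
(k+1)\|d\|_2^2+2(k+1)B(V,V)\le(H,\Gamma H)-c\|V\|_*^2+C\|V_1\|_2^2.
\end{equation}
\end{lemma}

\begin{proof}
We have $\|H\|_{-1}^2\le C(H,\Gamma H)$, and \eqref{parts} gives
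$\|d\,x+\nabla d\|_{-1}\le C\|d\|_2$. This proves the first claim. For the second,
put
$$Q(V)=(H,\Gamma H)-(k+1)\|d\|_2^2-2(k+1)B(V,V).$$
It is enough to prove that $Q(V)\ge c\|V\|_*^2$ when $V_1=0$. Indeed, for a
general $V$ write $V=V_1+V'$. Linear fields form a finite-dimensional space and
$B(V_1,V')=0$, so
$$Q(V)\ge Q(V')-C\|V_1\|_2\|V'\|_*-C\|V_1\|_2^2,$$
and \eqref{quadineq} follows by the arithmetic-geometric mean inequality.

For even $m\ge0$, let $\mathcal V_m$ consist of the fields $Yx+\nabla Y'$, where
$Y$ and $Y'$ are spherical harmonics of degree $m$. For $m\ge2$ this space is
spanned by the fields
\begin{align*}
Y^-&=mYx+\nabla Y=\bar\nabla\big(|x|^mY(x/|x|)\big),\\
Y^+&=(m+k-2)Yx-\nabla Y=-\bar\nabla\big(|x|^{2-k-m}Y(x/|x|)\big).
\end{align*}
These are gradients of homogeneous harmonic functions, so their coordinates are
spherical harmonics of degrees $m-1$ and $m+1$, respectively. By \eqref{N},
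$$NY^-=-(m-1)Y^-,\qquad NY^+=(m+k-1)Y^+.$$
The spaces $\mathcal V_m$ are mutually orthogonal. Their orthogonal complement
$\mathcal V$ in the space of odd fields consists of the divergence-free tangent
fields. All these spaces are invariant under $G$, $\Gamma$, $NG$, and the maps
$V\mapsto H$ and $V\mapsto V_1$. The map $V\mapsto d$ sends them to mutually
orthogonal spaces. Hence $Q$ and $\|\cdot\|_*^2$ split into sums, and we may treat
each space separately, assuming $V_1=0$.

The space $\mathcal V_0$ contains only linear fields. In $\mathcal V_2$ we have
$V=Y^+$, so $d=kY$ and $H=-(k+1)\nabla Y$. Since $\gamma_1=\gamma_3=1$ and
$\lambda_3=3(k+1)$,
\begin{align*}
Q(V)&=\Big(2k(k+1)^2-(k+1)k^2-\frac23k(k+1)(k+2)\Big)\|Y\|_2^2\\
&=\frac13k(k+1)(k+2)\|Y\|_2^2\ge c\|V\|_*^2.
\end{align*}

Let $m\ge4$. Since $N$ is positive on the fields $Y^+$ and
$\lambda_{m+1}\ge\lambda_{m-1}$, formula \eqref{NVV} gives
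$$B(V,V)\le\frac{(V,NV)}{\lambda_{m-1}}
=\frac{\|H\|_2^2-(m-1)(m+k-1)\|d\|_2^2}{\lambda_{m-1}}
\le\frac{\|H\|_2^2}{\lambda_{m-1}}-\|d\|_2^2.$$
From $\lambda_{m-1}\ge3(k+1)$ and $\lambda_{m+1}\le3\lambda_{m-1}$ we get
$2(k+1)/\lambda_{m-1}\le\frac23\gamma_{m+1}$. Also
$(H,\Gamma H)\ge\gamma_{m+1}\|H\|_2^2$. Therefore
$$Q(V)\ge\frac13(H,\Gamma H)+(k+1)\|d\|_2^2.$$

Finally, on $\mathcal V$ we have $d=0$, $H=V$, and $B(V,V)=(V,GV)$ by \eqref{N}.
Since $2(k+1)/\lambda_\ell\le\frac23\gamma_\ell$ for $\ell\ge3$, we get
$Q(V)\ge\frac13\|V\|_*^2$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
For every $k\ge2$ there is $\eta_k>0$ with the following property. Let $n\ge k$,
and let $K\subset\R^n$ be an origin-symmetric convex body whose two-dimensional
central sections are all within Banach--Mazur distance $1+\eta_k$ of a disc. Then
for every $E$ there is a random linear projection $P$ onto $E$ such that
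\begin{equation}\label{goal}
\E\vol_k\big(P(K\cap F)\big)\le\vol_k(K\cap E)\quad\text{for every }F.
\end{equation}
Consequently, $\Area(D)\le\Area(f)$ whenever $f$ spans a flat $k$-dimensional
disc $D$, and $\mathcal A$ extends to a convex function on $\Lambda^k\R^n$.
\end{theorem}

\begin{proof}
By Lemma \ref{proj} we only need to prove \eqref{goal}. Let $\eps>0$ be small,
take $\eta_k=\eta(k,\eps)$, and identify $E$ with $\R^k$ as in Lemma
\ref{almost}. We write $o(1)$ for a quantity whose absolute value is bounded by
a function of $k$ and $\eps$ that tends to zero with $\eps$.

\medskip
\noindent{\it Construction of $P$.}
For $x\in S$ choose a norming functional $g_x$ so that $x\mapsto g_x$ is odd and
Borel. For example, take the shortest one in a fixed Euclidean norm on the dual
space. For almost every $x$, the restriction of $g_x$ to $E$ is
$\bar\nabla\|x\|$. Put
$$Z=\int\|x\|^{-k}=\frac{\vol_k(K\cap E)}{\kappa_k},\qquad
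P_0z=\frac kZ\int g_x(z)\,x\,\|x\|^{-k-1}.$$
For $z\in E$, passing from $S$ to the boundary of $K\cap E$, with outer unit
normal $\nu$, and using the divergence theorem, we get
$$P_0z=\frac1{\vol_k(K\cap E)}\int_{\partial(K\cap E)}
\langle\nu(y),z\rangle\,y\,dy=z.$$
Thus $P_0$ is a projection onto $E$. If $y$ is the vector from Lemma
\ref{almost}(b), then $|y|\le(1+\eps)\|z\|$ and $|P_0z-y|\le C\eps\|z\|$.
Together with \eqref{subgr}, this shows that the odd function
$$\varphi_z(x)=g_x(z-P_0z)$$
satisfies $\|\varphi_z\|_\infty\le C\sqrt\eps\,\|z\|$. It depends linearly on $z$
and vanishes when $z\in E$.

Let $x$ be a uniformly distributed point of $S$, let $\tau=\pm1$ be an
independent fair sign, and define
$$Pz=P_0z+\tau\Big(k(k+1)\eps^{-1/4}\varphi_z(x)\,x
+\eps^{1/4}\nabla G\varphi_z(x)\Big).$$
This is a linear projection onto $E$. By \eqref{ell},
$$|Pz-P_0z|\le C\eps^{1/4}\|z\|,\qquad|Pz|\le2\|z\|.$$

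\medskip
\noindent{\it Reduction to an inequality on the sphere.}
Fix $F$, and let $z\in F$ have $\|z\|=1$. Complete a multiple of $z$ to a basis of
$F$ that is orthonormal for the John ellipsoid of $K\cap F$. John's theorem and
Hadamard's inequality give
$$\vol_k(P(K\cap F))\le C|Pz|\le C\big(|P_0z|+\eps^{1/4}\big).$$
So there is $\theta=\theta(k)>0$ such that, for small $\eps$, inequality
\eqref{goal} holds if $|P_0z|\le\theta$ for some such $z$.

We may therefore assume that the restriction of $P_0$ to $F$ has an inverse
$J:E\to F$ with $\|Jy\|\le|y|/\theta$. Define odd fields $u$, $U$ and a function
$w$ by
$$\langle u(x),y\rangle=g_x(Jy),\qquad
\langle U(x),y\rangle=\varphi_{Jy}(x),\qquad
w(y)=\sup_{x\in S}\langle u(x),y\rangle.$$
Then $u=\bar\nabla\|x\|+U$ almost everywhere, and $|U|$ and $|u-x|$ are at most
$C\sqrt\eps$. Hence $w$ is a norm and $w=1+o(1)$ on $S$. The identity
$P_0(Jy-y)=0$ means that
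\begin{equation}\label{orth}
\int U\otimes x\,\|x\|^{-k-1}=0.
\end{equation}
Since $w(y)\le\|Jy\|$, we have
$\vol_k(P(K\cap F))\le|\det PJ|\,\kappa_k\int w^{-k}$. It remains to prove that
\begin{equation}\label{goal2}
\E|\det PJ|\cdot\frac1Z\int w^{-k}\le1.
\end{equation}

On $S$, put
$$d=w-\|\cdot\|,\qquad b=w-\langle u,x\rangle=d-\langle U,x\rangle,\qquad
V=U+bx.$$
Then $b\ge0$ by the definition of $w$. Write $\beta=\int b$. Since
$\langle V,x\rangle=d$, we have
$$V=d\,x+\nabla d+H,$$
where $H$ is the tangential part of $u-\bar\nabla w$. The functions $d$ and $b$
are uniformly $o(1)$, and by \eqref{subgr} so is $H$. In particular,
\begin{equation}\label{b2}
\|b\|_2^2\le o(1)\beta.
\end{equation}

\medskip
\noindent{\it The two factors.}
By \eqref{orth}, $\int d\,\|x\|^{-k-1}=\int b\,\|x\|^{-k-1}=(1+o(1))\beta$.
Taylor's formula for $w^{-k}=(\|x\|+d)^{-k}$ now gives
\begin{equation}\label{volume}
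\frac1Z\int w^{-k}=1-(k+o(1))\beta+\Big(\frac{k(k+1)}2+o(1)\Big)\|d\|_2^2.
\end{equation}

Next, $PJ=I+\tau(T'+T'')$, where, in coordinates,
$$T'_{ij}=k(k+1)\eps^{-1/4}x_iU_j(x),\qquad
T''_{ij}=\eps^{1/4}\big(\nabla GU_j(x)\big)_i.$$
Both matrices are $o(1)$, so $\det PJ>0$. Expand the determinant in $T'$ and
$T''$. Averaging in $\tau$ removes the terms of odd degree. Since $T'$ has rank at
most one, the terms of degree two or more in $T'$ vanish. The mixed term of
degree two is
$$\tr T'\tr T''-\tr(T'T'')=k(k+1)\langle U,NGU\rangle.$$
Every other nonconstant term has degree at least two in $T''$, and is bounded by
$C\sqrt\eps\,|\nabla GU|^2$. Thus
$$\E|\det PJ|=1+k(k+1)B(U,U)+o(1)\|U\|_{-1}^2.$$
Substitute $U=V-bx$. By \eqref{Bbound},
$$|B(U,U)-B(V,V)|\le C\|b\|_2\|V\|_{-1}+C\|b\|_2^2.$$
Using \eqref{b2} and the first claim of Lemma \ref{quad}, we obtain
\begin{equation}\label{det}
\E|\det PJ|=1+k(k+1)B(V,V)+o(1)\big(\|V\|_*^2+\beta\big).
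\end{equation}

\medskip
\noindent{\it The linear part of $V$.}
By \eqref{orth},
$$\int V\otimes x=\int V\otimes x\,\big(1-\|x\|^{-k-1}\big)
+\int b\,x\otimes x\,\|x\|^{-k-1}.$$
The field $x(1-\|x\|^{-k-1})$ has gradient $o(1)$ by \eqref{subgr}, so the first
term on the right is $o(1)\|V\|_{-1}$. The second is at most $C\beta$, and
$\beta=o(1)$. Hence
\begin{equation}\label{linear}
\|V_1\|_2^2\le o(1)\big(\|V\|_*^2+\beta\big).
\end{equation}

\medskip
\noindent{\it A lower bound for $\beta$.}
Let $X$ be the tangential part of $\Gamma H$. By \eqref{ell},
$\|X\|_{C^1}=o(1)$. Since $H$ is tangent, $\gamma_\ell\le1$, and
$\lambda_\ell\gamma_\ell\le9(k+1)$, we have
$$(H,X)=(H,\Gamma H),\qquad\|X\|_2^2\le(H,\Gamma H),\qquad
\|X\|_{1,2}^2\le C(H,\Gamma H).$$
The definition of $w$ gives
$$w(x+X)\ge\langle u,x+X\rangle=w(x)-b+\langle\nabla w+H,X\rangle$$
almost everywhere. Integrating and applying Lemma \ref{taylor}, we get
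\begin{equation}\label{beta}
\beta\ge\Big(\frac12+o(1)\Big)(H,\Gamma H).
\end{equation}

\medskip
\noindent{\it Conclusion.}
Use $\log s\le s-1$ for each factor in \eqref{goal2}. By \eqref{volume} and
\eqref{det}, the logarithm of the product is at most
$$-(k+o(1))\beta+\frac k2\Big((k+1)\|d\|_2^2+2(k+1)B(V,V)\Big)+o(1)\|V\|_*^2.$$
By \eqref{quadineq} and \eqref{linear}, this is at most
$$-(k+o(1))\beta+\frac k2(H,\Gamma H)-(c+o(1))\|V\|_*^2.$$
By \eqref{beta}, the last expression is at most $-(c+o(1))\|V\|_*^2$. It is
nonpositive once $\eps$ is small in terms of $k$ alone. This proves
\eqref{goal2}.
\end{proof}

\begin{remark}
Every two-dimensional subspace of $\ell_p^n$ is within distance $2^{|1/p-1/2|}$ of
the Euclidean plane \cite{L}. Thus Theorem \ref{main} applies to $\ell_p^n$ for
all $n$ as soon as $|1/p-1/2|\le\log_2(1+\eta_k)$.
\end{remark}

\begin{remark}
The projection in Theorem \ref{main} cannot in general be deterministic. Let
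$\psi\ne0$ be a spherical harmonic of degree $4$, extended to $\R^k$ with
homogeneity one. The coordinates of $U=\bar\nabla\psi$ contain only harmonics of
degrees $3$ and $5$. For small $t>0$ consider the norm on $\R^k\times\R^k$ given by
$$\|(y,y')\|=\max\Big\{\max_{x\in S}
\big(\langle x,y\rangle+t\langle U(x),y'\rangle\big),\ (1-t)|(y,y')|\Big\}.$$
It tends to the Euclidean norm as $t\to0$. Let $E=\R^k\times\{0\}$. For a small
matrix $A$ and $y\in S$ we have
$\|(y,Ay)\|=1+t\langle U(y),Ay\rangle+O(|A|^2)$, and so
$$\vol_k\{y:\|(y,Ay)\|\le1\}=\kappa_k+O(|A|^2).$$
If the projection $(y,y')\mapsto y+My'$ satisfies \eqref{goal}, then
$\det(I+MA)\le1+O(|A|^2)$, which forces $M=0$. But for small $s\neq0$ the function
$|y|+st\psi(y)$ is convex, and it equals $\|(y,sy)\|$. By Jensen's inequality its
unit ball has volume greater than $\kappa_k$, so $M=0$ fails too. For $k=2$,
normed spaces without area-nonincreasing projections were constructed in
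\cite{V}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ANRY} M.~A.~Alfonseca, F.~Nazarov, D.~Ryabogin, and V.~Yaskin,
{\it A solution to the fifth and the eighth Busemann--Petty problems in a small
neighborhood of the Euclidean ball}, Adv. Math. {\bf 390} (2021), 107920.

\bibitem{Ba} K.~Ball, {\it Volumes of sections of cubes and related problems},
Lecture Notes in Math., vol. 1376, Springer, 1989, 251--260.

\bibitem{Be} A.~Bernig, {\it Centroid bodies and the convexity of area
functionals}, J. Differential Geom. {\bf 98} (2014), 357--373.

\bibitem{BI} D.~Burago and S.~Ivanov, {\it Minimality of planes in normed
spaces}, Geom. Funct. Anal. {\bf 22} (2012), 627--638.

\bibitem{Bu1} H.~Busemann, {\it Intrinsic area}, Ann. of Math. {\bf 48} (1947),
234--267.

\bibitem{Bu2} H.~Busemann, {\it A theorem on convex bodies of the
Brunn--Minkowski type}, Proc. Nat. Acad. Sci. U.S.A. {\bf 35} (1949), 27--31.

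\bibitem{BP} H.~Busemann and C.~M.~Petty, {\it Problems on convex bodies},
Math. Scand. {\bf 4} (1956), 88--94.

\bibitem{BS} H.~Busemann and E.~G.~Straus, {\it Area and normality},
Pacific J. Math. {\bf 10} (1960), 35--72.

\bibitem{DV} T.~De Pauw and I.~Vasilyev, {\it On the existence of mass minimizing
rectifiable $G$ chains in finite dimensional normed spaces},
Ann. Inst. Fourier {\bf 73} (2023).

\bibitem{FT} T.~Figiel and N.~Tomczak-Jaegermann, {\it Projections onto
Hilbertian subspaces of Banach spaces}, Israel J. Math. {\bf 33} (1979), 155--171.

\bibitem{I} S.~Ivanov, {\it Volumes and areas of Lipschitz metrics},
St. Petersburg Math. J. {\bf 20} (2009), 381--405.

\bibitem{KPZ} A.~Koldobsky, G.~Paouris, and M.~Zymonopoulou, {\it Isomorphic
properties of intersection bodies}, J. Funct. Anal. {\bf 261} (2011), 2697--2716.

\bibitem{L} D.~R.~Lewis, {\it Finite dimensional subspaces of $L_p$},
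Studia Math. {\bf 63} (1978), 207--212.

\bibitem{P} G.~Pisier, {\it The volume of convex bodies and Banach space
geometry}, Cambridge University Press, 1989.

\bibitem{T} A.~C.~Thompson, {\it Minkowski geometry}, Cambridge University Press,
1996.

\bibitem{V} I.~Vasilyev, {\it On Busemann--Hausdorff densities of dimension two
and of codimension two, with an application to Plateau problem},
arXiv:2203.17160.

\bibitem{Y} V.~Yaskin, {\it On a generalization of Busemann's intersection
inequality}, arXiv:2208.03882.

\end{thebibliography}

\end{document}
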